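\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\theta}{\vartheta}
\renewcommand{\phi}{\varphi}
\allowdisplaybreaks[1]

\begin{document}

\begin{center}
{\large\sc Minimax Manifold Estimation with Non-Regular Errors}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\begin{center}{\bf Abstract}\end{center}
\begin{small}
A $d$-dimensional submanifold of $\R^D$ with smoothness $s\ge2$ is to be recovered in Hausdorff distance from $n$ noisy points. The noise is bounded, and its radius may be any number below the reach. For additive errors with density proportional to $(\sigma^2-\norm y^2)_+^\beta$ we determine the minimax rate, including its logarithmic factor, for all $d$, $D$, $s$ and $\beta\ge0$. The rate does not depend on $D$ and undergoes a phase transition at $\beta+d/2=1$. For perpendicular errors we attain the rate $(\log n/n)^{s/(s+d)}$ in almost quadratic time. These results answer two questions of Genovese, Perone-Pacifico, Verdinelli and Wasserman. The estimators are localized by a pilot and use the observations close to the boundary of the support.
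\end{small}

\section{Introduction}\label{S1}

Recovering a low-dimensional manifold from a point cloud is a basic problem of geometric inference, and its minimax theory depends heavily on the noise. Without noise, a $d$-dimensional submanifold of $\R^D$ with positive reach can be estimated in Hausdorff distance at the optimal rate $(\log n/n)^{2/d}$, see Genovese et al.\ (2012b) and Kim and Zhou (2015). Aamari and Levrard (2019) obtain $(\log n/n)^{s/d}$ for smoothness $s$ by local polynomial patches. Their bound survives bounded noise as long as the amplitude stays below this rate. Puchkin and Spokoiny (2022) admit larger amplitudes, which still tend to zero. Gaussian noise of fixed variance, in contrast, permits only logarithmic rates (Genovese et al., 2012b).

Bounded noise of fixed amplitude lies between these extremes. Genovese et al.\ (2012a) consider errors which are uniform on a ball in the normal space. They reach the rate $n^{-2/(2+d)}$, up to logarithms, by maximizing the likelihood over an exponentially large net of manifolds, while their practical estimator has a rate depending on $D$. They end with two problems. One is to find the minimax rate for additive, spherically symmetric errors. The other, which they regard as the most important, is to attain $n^{-2/(2+d)}$ with a computationally tractable estimator. The best tractable result known to us is due to Aizenbud and Sober (2021), who obtain the regression rate $n^{-s/(2s+d)}$ for the uniform law on a tube around the manifold. For additive bounded errors, Genovese et al.\ (2012c) give upper bounds for planar curves, and we are not aware of matching bounds in any dimension. We solve the first problem for the errors described in the abstract, and the second in a considerably wider model.

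Our starting point is the work of Meister and Rei{\ss} (2013) on regression with discontinuous error densities. They show that, after a linear correction by a pilot estimator from an independent subsample, local extremes carry all the information, and that the limit is a Poisson point process with a support boundary. Their pilot is a local polynomial whose error band contains all nearby observations. For rates in such models see also Hall and van Keilegom (2009) and Jirak et al.\ (2014). We transfer this scheme to manifolds, where the band becomes a tube. There is now no design variable: the fibre to which an observation belongs depends on the unknown manifold. The pilot supplies approximate fibres. Misaligned fibres can only make the tube look thicker, so we can select the alignment by minimizing the thickness.

If the density decays quickly at the boundary of the tube and $s>2$, the extremes are no longer optimal. They then serve as the pilot for one further linear correction, based on a thin boundary layer. This step uses wave packets with parabolic scaling, a tool from Smith (1998) and Cand\`es and Demanet (2005), which Cand\`es and Donoho (2002) applied to statistical inverse problems. The Fourier transform of the error density has zeros. We avoid dividing by them at the price of a shifted copy of the test function which misses the support. In one dimension this device is familiar from Groeneboom and Jongbloed (2003) and Belomestny and Goldenshluger (2021).

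Section \ref{S2} contains the models, the results and an outline of the estimator. Pilot estimators of constant accuracy are built in Section \ref{S3} and refined by local extremes in Section \ref{S4}. Section \ref{S5} treats the boundary layer and Section \ref{S6} the lower bounds. The proofs are completed in Section \ref{S7}, and Section \ref{S8} discusses the phase transition and the limitations.

\section{Model and main results}\label{S2}

We fix integers $1\le d<D$ and a real number $s\ge2$, and put $m=D-d$. The reach of a set is the supremum of all $r$ such that every point at distance less than $r$ has a unique nearest point in the set. We choose the unit of length so that the reach is at least one.

\begin{defn}
The parameter set $\Theta$ consists of the compact $d$-dimensional submanifolds $M$ of the ball $B(0,C_\Theta)\subset\R^D$ which have no boundary, reach at least one and the following property. Over the ball of radius $1/4$ in each tangent plane, $M$ is locally the graph of a function with $s$-H\"older norm at most $C_\Theta$. This norm controls the derivatives up to order $\lceil s\rceil-1$ and the H\"older constant of the last one.
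\end{defn}

For $s=2$ and large $C_\Theta$ the last property follows from the bound on the reach. We write $S=\{y:\dist(y,M)\le\sigma\}$ for the tube of radius $\sigma<1$, and $\pi(y)$ for the nearest point of $M$.

\begin{defn}
Let $\sigma\in(0,1)$ and $\beta\ge0$ be fixed and known. In experiment $\mathcal A_n$ we observe
\[ Y_j=X_j+Z_j,\qquad j=1,\dots,n, \]
where all $X_j$ and $Z_j$ are independent. The $X_j$ have an unknown law $\mu$ on $M\in\Theta$, whose density with respect to the volume measure lies in $[c_0,1/c_0]$. The $Z_j$ have the density $g(y)\propto(\sigma^2-\norm y^2)_+^\beta$ on $\R^D$. For $\beta=0$ this is the uniform density on a ball.
\end{defn}

\begin{defn}
Let $a\ge1$ and $0<\sigma\le\sigma_0<1$, where $\sigma$ may depend on $n$. In experiment $\mathcal B_n$ we observe i.i.d.\ $Y_1,\dots,Y_n$ with an unknown density $p$ which vanishes outside the tube $S$ of some $M\in\Theta$ and satisfies
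\begin{equation}\label{dens}
p(y)\ge c_0\,\sigma^{-m}\big(1-\dist(y,M)/\sigma\big)^{a-1},\qquad y\in S .
\end{equation}
\end{defn}

For $a=1$ and small $c_0$, experiment $\mathcal B_n$ contains the perpendicular model of Genovese et al.\ (2012a) and the uniform law on $S$. No smoothness, symmetry or centring is required of $p$.

The minimax risk of an experiment is $\inf_{\hat M}\sup E\,d_H(\hat M,M)$. Here $d_H$ is the Hausdorff distance, the infimum runs over all estimators with values in the compact sets, and the supremum over all admissible laws. For the lower bounds we suppose that $C_\Theta$ and $1/c_0$ exceed a constant depending on $d$, $D$ and $s$.

\begin{thm}\label{T1}
Put $a=1+\beta+d/2$. The minimax risk in $\mathcal A_n$ is of exact order
\[
r_n=\begin{cases}
(\log n/n)^{s/(as+d)}, & a<2\ \text{ or }\ s=2,\\[1mm]
n^{-s/(2s+d)}, & a=2\ \text{ and }\ s>2,\\[1mm]
(\log n/n)^{s/(2s+2a+d-4)}, & a>2\ \text{ and }\ s>2 .
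\end{cases}
\]
\end{thm}

For uniform errors on a ball and no smoothness beyond the reach, the rate is thus $(\log n/n)^{1/(d+1)}$. For smoother manifolds with $d\ge3$ it is $(\log n/n)^{s/(2s+2d-2)}$.

\begin{thm}\label{T2}
(a) In $\mathcal B_n$ there is an estimator whose maximal risk is at most a constant times
\begin{equation}\label{rateB}
\max\Big\{\Big(\frac{\sigma^a\log n}{n}\Big)^{s/(as+d)},\ \Big(\frac{\log n}{n}\Big)^{s/d}\Big\},
\end{equation}
uniformly in $\sigma\le\sigma_0$. It can be computed with $O(n^2\log^{C}n)$ arithmetic operations for an absolute constant $C$.

(b) For $a=1$ the minimax risk in $\mathcal B_n$ is of exact order \eqref{rateB}, even if $p$ is known to be uniform on $S$.
\end{thm}

The case $a=1$, $s=2$ with fixed $\sigma$ gives the rate $(\log n/n)^{2/(2+d)}$ asked for by Genovese et al.\ (2012a). The estimators are obtained as follows.
\begin{enumerate}
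\item Locate $M$ with constant accuracy as the deepest part of the point cloud, and cover it by finitely many charts.
\item At each point of a grid in each chart, fit a pilot polynomial on a window of constant size.
\item Halve the window. Express a fresh subsample in the normal coordinates of the pilot, and correct the pilot by the centre of the thinnest enclosing tube. This is a convex program.
\item Repeat step (3) until the window has radius $h_n$, defined by
\begin{equation}\label{hn}
n\,h_n^d\,\min(1,h_n^s/\sigma)^a=A\log n
\end{equation}
with a large constant $A$. Note that $h_n^s$ is of the order \eqref{rateB}.
\item In the last two cases of Theorem \ref{T1}, add a weighted least squares correction whose moments are estimated by deconvolution.
\item Return the union of the graphs of the polynomials.
\end{enumerate}
In steps (1)--(4) the radius $\sigma$ enters only through the bound $\sigma_0$ and the choice of $h_n$.

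The symbols $\lesssim$, $\asymp$ and $O$ refer to constants which depend only on the fixed parameters of the model, and $c$ is a small positive constant of this kind. We put $\sigma_1=(1+\sigma_0)/2$ and $\sigma_2=(1+\sigma_1)/2$, with $\sigma_0=\sigma$ in $\mathcal A_n$. The sample size is always assumed to be large.

\section{Pilot estimators}\label{S3}

We use the following properties of $M\in\Theta$, see Federer (1959, Theorems 4.8 and 4.18) and Niyogi et al.\ (2008). If $\nu$ is normal to $M$ at $\gamma$ and $\norm\nu<1$, then $\pi(\gamma+\nu)=\gamma$. The second fundamental form is bounded by one. The set $M\cap B(\gamma,1/4)$ lies on the local graph at $\gamma$, and $M\cap B(\gamma,r)$ has volume $\asymp r^d$ for $r\lesssim1$. For $\gamma,\gamma'\in M$ and $v=\gamma'-\gamma$,
\begin{equation}\label{fed}
\text{the component of $v$ normal to $M$ at $\gamma$ has length at most }\norm v^2/2 .
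\end{equation}
Let $\nu\in\R^D$ be arbitrary with $\norm\nu<1$, and let $\nu_T$ be its tangential component at $\gamma$. Then \eqref{fed} gives
\begin{equation}\label{R1}
\norm{\gamma+\nu-\gamma'}^2\ge\norm\nu^2+(1-\norm\nu)\norm v^2-2\norm{\nu_T}\norm v ,
\end{equation}
and minimizing over $\norm v$ yields
\begin{equation}\label{R2}
\dist(\gamma+\nu,M)^2\ge\norm\nu^2-\frac{\norm{\nu_T}^2}{1-\norm\nu}.
\end{equation}

\begin{lem}\label{Ldens}
In $\mathcal A_n$ the observations have a density $p(y)\asymp(\sigma-\dist(y,M))_+^{a-1}$ with $a=1+\beta+d/2$. In particular \eqref{dens} holds, with a different constant.
\end{lem}

\begin{proof}
Let $y=\gamma+\nu\in S$ with $\gamma=\pi(y)$, and $T=\sigma^2-\norm\nu^2\asymp\sigma-\norm\nu$. By \eqref{fed}, every $\gamma'=\gamma+v\in M$ satisfies
\[ T-2\norm v^2\le\sigma^2-\norm{y-\gamma'}^2\le T-(1-\sigma)\norm v^2 . \]
Hence $p(y)=\int g(y-\gamma')\,\mu(d\gamma')\asymp T^\beta T^{d/2}$.
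\end{proof}

Until the end of Section \ref{S4} we may therefore work in $\mathcal B_n$. The first pilot is a coarse version of the simple estimator of Genovese et al.\ (2012a).

\begin{lem}\label{Lpilot}
For every small $\eta>0$, a set $\tilde M$ of bounded cardinality can be computed from $\lfloor n/4\rfloor$ observations in $O(n)$ operations such that $d_H(\tilde M,M)\le\eta$ with probability at least $1-C_\eta e^{-c_\eta n}$.
\end{lem}

\begin{proof}
Put $\delta=\eta/8$. Every ball of radius $\delta/2$ with centre $y\in S$ has probability bounded below in terms of $\delta$. Indeed, if $\sigma\le\delta/8$, it contains the $\sigma/2$-neighbourhood of $M\cap B(\pi(y),\delta/4)$, which has volume $\gtrsim\delta^d\sigma^m$. Otherwise it contains a ball of radius $\delta/32$ on which $\dist(\cdot,M)\le\sigma-\delta/32$. By a union bound over a net, we may thus assume that each point of $S$ is within $\delta$ of an observation.

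Let $\mathcal L$ be a lattice with covering radius $\delta/2$, and let $\hat S$ consist of its points within $3\delta$ of an observation. Then $\hat S$ contains all lattice points with $\dist(\cdot,M)\le\sigma+2\delta$ and none with $\dist(\cdot,M)>\sigma+3\delta$. For $y\in\hat S$ put $\Delta(y)=\dist(y,\mathcal L\setminus\hat S)$. We have
\[ \sigma+2\delta\le\Delta(y)+\dist(y,M)\le\sigma+5\delta . \]
The left bound is the triangle inequality. For the right one, follow a normal ray through $y$ up to distance $\sigma+4\delta$ from $M$ and round to $\mathcal L$. Hence $\max\Delta\in[\sigma+\delta,\sigma+5\delta]$. The set $\tilde M=\{y\in\hat S:\Delta(y)\ge\max\Delta-4\delta\}$ contains every lattice point within $\delta/2$ of $M$, and none farther away than $8\delta$.
\end{proof}

The construction involves a large constant $K$ and small constants $\rho$, $h_0$ and $\eta=h_0^s\le\rho^2$. They are chosen in this order, each in terms of the previous ones. In this section and the next, the constants implied by $\lesssim$ do not depend on them. We assume from now on that $d_H(\tilde M,M)\le\eta$.

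For each $o\in\tilde M$ we select, from a fixed $\rho$-net of $d$-planes through $o$, the plane which minimizes the maximal distance to the points of $\tilde M\cap B(o,\rho)$. By \eqref{fed} the minimum is $O(\rho^2)$. Every point of the tangent disc of radius $\rho/2$ at $\pi(o)$ is within $O(\rho^2)$ of $\tilde M\cap B(o,\rho)$. So the selected plane makes an angle $O(\rho)$ with the tangent plane.

A \emph{chart} is a system of orthonormal coordinates $(x,z)\in\R^d\times\R^m$ with origin $o$ in which this plane is $\{z=0\}$. By the inverse function theorem, $M\cap B(o,1/8)$ lies on the graph of a function $f$, this graph is contained in $M$, and the $s$-H\"older norm of $f$ is $O(1)$. Moreover $\norm{\nabla f}\lesssim\rho$ on $B(0,2\rho)$. We choose $\rho$ so small that
\begin{equation}\label{slope}
\norm{\nabla f}\le\kappa:=K^{-2}\quad\text{on }B(0,2\rho).
\end{equation}
The graphs over $B(0,\rho/2)$ in all charts cover $M$.

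Fix a chart and a point $x_0\in B(0,\rho)$. We write $U_h=B(x_0,h)$, and $\norm\cdot_h$ for the supremum norm on $U_h$. Let $\Pi$ be the space of polynomial maps $\R^d\to\R^m$ of degree less than $s$, and $f_0\in\Pi$ the Taylor polynomial of $f$ at $x_0$. Then $\norm{f-f_0}_h\lesssim h^s$. By equivalence of norms and scaling, all $\theta\in\Pi$ satisfy the Markov inequality $\norm{\nabla^l\theta}_h\lesssim h^{-l}\norm\theta_h$.

\begin{lem}\label{Linit}
Let $h\in(h_0/2,h_0]$, and let $\theta\in\Pi$ minimize the maximum of $\norm{z-\theta(x)}$ over the points $(x,z)\in\tilde M\cap B(o,1/10)$ with $x\in U_h$. If $K$ is large, then $\norm{f-\theta}_h\le Kh^s$.
\end{lem}

\begin{proof}
These points satisfy $\norm{z-f_0(x)}\lesssim\eta+h^s\lesssim h^s$, hence $\norm{\theta(x)-f_0(x)}\lesssim h^s$. Their first coordinates are $2\eta$-dense in $U_h$, and $\eta/h$ is small. The Markov inequality extends the bound to $U_h$.
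\end{proof}

\section{Localization and local extremes}\label{S4}

We describe the passage from the window $U_{2h}$ to $U_h$, given a pilot $q_0\in\Pi$ and $n'$ observations independent of it.

\begin{defn}\label{Dstep}
The set of candidates is $\mathcal Q=\{q_0\}$ if $s>2$, and
\[ \mathcal Q=\{q_0+B(\cdot-x_0):\ B\in h\Z^{m\times d},\ \norm B\le K^2h\}\quad\text{if }s=2 . \]
For $q\in\mathcal Q$ let $N(x)=\{(-\nabla q(x)^\top w,w):w\in\R^m\}$ be the normal space of the graph of $q$, and let $P_xw$ be the orthogonal projection of $(0,w)$ onto $N(x)$. An observation is called \emph{local} for $q$ if
\begin{equation}\label{coord}
Y_j=(x_j,q(x_j))+\nu_j\quad\text{with }x_j\in U_h,\ \nu_j\in N(x_j),\ \norm{\nu_j}\le\sigma_1 .
\end{equation}
The corrected polynomial $\hat\theta$ is obtained by minimizing, over $(q,\theta)\in\mathcal Q\times\Pi$, the radius
\[ R_q(\theta)=\max_{j\text{ local for }q}\norm{\nu_j-P_{x_j}(\theta-q)(x_j)} . \]
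\end{defn}

The number of candidates is bounded, and each $R_q$ is convex.

\begin{prop}\label{Pstep}
Let $K$ be large and $2h\le h_0$. If $\norm{f-q_0}_{2h}\le K(2h)^s$, then $\norm{f-\hat\theta}_h\le Kh^s$ with probability at least
\[ 1-C_K\exp\big(-c\,n'h^d\min(1,h^s/\sigma)^a\big). \]
\end{prop}

\begin{proof}
\emph{Normal coordinates.} The Markov inequality, applied to $q_0-f_0$, gives $\norm{\nabla^l(f-q_0)}_{2h}\lesssim Kh^{s-l}$ for $l=1$, and for $l=2$ if $s>2$. For small $h_0$, every candidate therefore satisfies
\begin{equation}\label{cand}
\norm{f-q}_h\lesssim K^2h^s,\qquad\norm{\nabla q}_h\le2\kappa,\qquad\norm{\nabla^2q}_h\le2/(1+\sigma_2).
\end{equation}
Here $\norm{\nabla^2q}$ is the supremum of $\norm{\nabla^2q[v,v]}$ over unit vectors. The last bound is trivial for $s=2$, where $q$ is affine. For $s>2$ it follows from $\norm{\nabla^2f}\le(1+\kappa^2)^{3/2}$, a consequence of the bound on the second fundamental form.

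If $y$ is of the form \eqref{coord}, the function $x\mapsto\frac12\norm{y-(x,q(x))}^2$ has Hessian at least $1-2\sigma_2/(1+\sigma_2)>0$ on $U_h$. Thus the representation \eqref{coord} is unique. The Jacobian of the map $(x,\nu)\mapsto(x,q(x))+\nu$ is at least $(1-\sigma_1\norm{\nabla^2q}_h)^d\gtrsim1$.

\emph{The centre of a fibre.} Put $u=f-q$ and fix $x\in U_h$. The map
\[ w\mapsto f(x-\nabla q(x)^\top w)-q(x) \]
is a contraction of the ball $\{\norm w\le2\norm{u(x)}\}$, with constant $2\kappa^2$. Its fixed point yields a point $\gamma(x)$ of $M$ in the fibre $(x,q(x))+N(x)$. By \eqref{slope} and \eqref{cand},
\begin{equation}\label{centre}
\norm{\gamma(x)-(x,f(x))}\lesssim\kappa\norm{u(x)}\lesssim h^s .
\end{equation}
Projecting onto $N(x)$ gives $\gamma(x)-(x,q(x))=P_xu(x)+O(h^s)$. If we write a local observation as $Y_j=\gamma(x_j)+\nu_j'$ with $\nu_j'\in N(x_j)$, we obtain for all $\theta\in\Pi$
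\begin{equation}\label{resid}
\nu_j-P_{x_j}(\theta-q)(x_j)=\nu_j'+P_{x_j}(f_0-\theta)(x_j)+O(h^s).
\end{equation}

\emph{One candidate has a small radius.} There is $q^*\in\mathcal Q$ with $\norm{\nabla q^*-\nabla f}_h\lesssim h^{s/2}$. For $s=2$ this holds by the choice of $\mathcal Q$, when $K$ is large. For $s>2$ it holds because $Kh^{s-1}\le h^{s/2}$ when $h_0$ is small. Consider an observation which is local for $q^*$. In view of \eqref{centre}, the component of $\nu_j'$ tangential to $M$ at $\gamma(x_j)$ has length $\lesssim h^{s/2}\norm{\nu_j'}$. Since $\norm{\nu_j'}\le\sigma_2$ and $Y_j\in S$, inequality \eqref{R2} gives $\sigma^2\ge\norm{\nu_j'}^2(1-O(h^s))$. By \eqref{resid},
\begin{equation}\label{up}
R_{q^*}(f_0)\le\sigma+O(h^s).
\end{equation}

\emph{A small radius forces accuracy, for every candidate.} By the Markov inequality there is a finite family of pairs $(V,e)$, where $V$ is a ball inside the unit ball of $\R^d$ and $e$ is a unit vector in $\R^m$, with the following property. For each element of $\Pi$ with supremum norm one on the unit ball, there is a pair such that this polynomial is within $1/10$ of $e$ on $V$.

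For each pair and each $q\in\mathcal Q$, let $F$ be the set of points $\gamma(x)+\nu'$ with
\[ x\in x_0+hV,\quad\nu'\in N(x),\quad(\sigma-h^s)_+<\norm{\nu'}\le\sigma,\quad\langle\nu',(0,e)\rangle\ge\norm{\nu'}/2 . \]
These points are of the form \eqref{coord}, and their distance to $M$ is at most $\norm{\nu'}$. By \eqref{dens} and the bound on the Jacobian, $F$ has probability
\[ \gtrsim h^d\int_{(\sigma-h^s)_+}^\sigma\sigma^{-m}(1-r/\sigma)^{a-1}r^{m-1}\,dr\gtrsim h^d\min(1,h^s/\sigma)^a . \]
With the probability stated in the proposition, each of these sets therefore contains an observation.

Let $q\in\mathcal Q$ and $\theta\in\Pi$ be arbitrary with $\lambda=\norm{f_0-\theta}_h>0$. Take the pair belonging to $(f_0-\theta)(x_0+h\,\cdot)/\lambda$, and an observation in the corresponding set $F$. The inner product of \eqref{resid} with $\nu_j'/\norm{\nu_j'}$ shows that
\begin{equation}\label{low}
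R_q(\theta)\ge\sigma+\big(\tfrac12-\tfrac1{10}\big)\lambda-O(h^s).
\end{equation}
Comparing \eqref{up} and \eqref{low} at the minimizer, we find $\norm{f-\hat\theta}_h\lesssim h^s$. The implied constant does not depend on $K$, so it is at most $K$ when $K$ is large.
\end{proof}

\begin{cor}\label{Cext}
Let $h_n$ be given by \eqref{hn} with $A$ large, and fix $O(n)$ points $x_0\in B(0,\rho)$ in each chart. From half of the sample we can construct polynomials $\hat\theta_{x_0}\in\Pi$ such that, with probability $1-O(n^{-s})$, all of them satisfy $\norm{f-\hat\theta_{x_0}}_{h_n}\le Kh_n^s$.
\end{cor}

\begin{proof}
Choose $J$ with $2^Jh_n\in(h_0/2,h_0]$ and start from Lemmas \ref{Lpilot} and \ref{Linit}. For $j=J-1,\dots,0$ apply Proposition \ref{Pstep} with $h=2^jh_n$ to a fresh block of $n'=\lfloor2^{-j-3}n\rfloor$ observations. As $d\ge1$, we have $n'h^d\min(1,h^s/\sigma)^a\gtrsim A\log n$ at every step. A union bound over the $O(n\log n)$ steps finishes the proof.
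\end{proof}

\section{Deconvolution in the boundary layer}\label{S5}

We now consider $\mathcal A_n$ with $a\ge2$ and $s>2$, and allow the constants to depend on $K$ and $A$. Let $h=r_n^{1/s}$, with $r_n$ from Theorem \ref{T1}. The widths of the boundary layers to be used form the set
\[
\mathcal T=\{h^2\}\ \text{ if }a>2,\qquad
\mathcal T=\{4^{-j}h^2:\ j\in\mathbb N_0,\ 4^{-j}h^2\ge h^{1+s/2}\}\ \text{ if }a=2 .
\]
We put $t_*=\min\mathcal T$. For $a=2$ we have $|\mathcal T|\asymp\log n$.

We condition on the first half of the sample and assume that the event in Corollary \ref{Cext} occurs. Fix a chart and $x_0$, and write $q=\hat\theta_{x_0}$. Since $h_n/h\to\infty$,
\begin{equation}\label{pil}
\norm{f-q}_{3h}\le Kh_n^s\le n^{-c}\,t_* .
\end{equation}
For $a=2$ the second inequality follows from $s>1+s/2$. For $a>2$ it follows from
\[ s(2s+2a+d-4)-2(as+d)=(s-2)(2s+d)>0 . \]
The coefficients of $q$ are bounded, by the Markov inequality on $U_{h_n}$. Interpolating between \eqref{pil} and the bound on the second derivatives gives $\norm{\nabla(f-q)}_{2h}\lesssim\sqrt{t_*}$.

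Write $r=\norm\xi$ and $\zeta=\beta+(D+1)/2$. The Fourier transform of $g$ is a multiple of $r^{1/2-\zeta}J_{\zeta-1/2}(\sigma r)$, see Stein and Weiss (1971, Theorem IV.4.15). We split the Bessel function into the two Hankel functions. These have no positive zeros, and their asymptotic expansions may be differentiated (Olver, 1974, Chapter 7). Hence, for $r\ge1$ and all $j\ge0$,
\begin{equation}\label{hankel}
\hat g(\xi)=H(r)e^{i\sigma r}+\overline{H(r)}e^{-i\sigma r},\qquad|H(r)|\asymp r^{-\zeta},\quad|H^{(j)}(r)|\lesssim r^{-\zeta-j}.
\end{equation}
For a Schwartz function $\phi$ whose Fourier transform vanishes on the unit ball we define $\mathcal D\phi$ by
\[ \widehat{\mathcal D\phi}(\xi)=\hat\phi(\xi)\,e^{-i\sigma r}/H(r). \]
The depth of a point $y\in S$ is $\varrho(y)=\sigma-\dist(y,M)$.

\begin{lem}\label{Lwave}
Let $b_1$ be a fixed smooth function supported in the unit ball of $\R^d$. Let $\Phi$ be a fixed Schwartz function on $\R^m$ whose Fourier transform vanishes on the unit ball. For $t\in\mathcal T$ put
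\[ \phi_t(x,z)=b_1\Big(\frac{x-x_0}h\Big)\,\Phi\Big(\frac{z-q(x)}t\Big). \]
Then, for every $N\ge0$,
\begin{align}
\Big|E\,\mathcal D\phi_t(Y_1)-\int\phi_t\,d\mu\Big|&\lesssim h^N,\label{bias}\\
\int_S(1+\varrho/t)^N|\mathcal D\phi_t|^2\,dy&\lesssim h^dt^{1-2a}.\label{var}
\end{align}
Here $Y_1$ stands for an observation from the second half of the sample.
\end{lem}

\begin{proof}
Put $\ell=\sqrt t$. A smooth partition of unity writes $\phi_t$ as a sum of $O((h/\ell)^d)$ packets
\[ \phi(x,z)=b_2\Big(\frac{x-x_1}\ell\Big)\,\Phi\Big(\frac{z-q(x)}{\ell^2}\Big). \]
The centres $x_1\in U_{2h}$ lie on a lattice of mesh $\asymp\ell$. The functions $b_2$ are supported in the unit ball and have uniformly bounded derivatives of each order. We first study one packet.

\emph{Symbols.} Take orthonormal coordinates $y=(y',y'')$ with origin $(x_1,q(x_1))$, where $y'$ is tangential and $y''$ is normal to the graph of $q$. Call a function $G(\ell\xi',\ell^2\xi'')$ a \emph{symbol} if it vanishes for $r<\ell^{-2}$ and $G$ stays in a bounded subset of the Schwartz space.

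Substitute $y=(\ell v,\ell^2w)$. The variables
\[ \bar v=(x-x_1)/\ell,\qquad\bar w=\big(z-q(x_1)-\nabla q(x_1)(x-x_1)\big)/\ell^2 \]
depend on $(v,w)$ through a linear map which is bounded and has a bounded inverse. In these variables $\phi=b_2(\bar v)\Phi(\bar w-Q(\bar v))$, where $Q$ is a polynomial with bounded coefficients. So $\phi(\ell v,\ell^2w)$ is bounded in the Schwartz space. Moreover, the partial Fourier transform of $\phi$ in $z$ vanishes at frequencies below $\ell^{-2}$. Consequently $\hat\phi$ is $\ell^{d+2m}$ times a symbol.

On the set $\{\ell^2r\ge1\}$, all derivatives of $\ell^2r$ with respect to the scaled variables $(\ell\xi',\ell^2\xi'')$ are bounded. By \eqref{hankel}, multiplication by $\ell^{2\zeta}/H(r)$, by $\overline{H(r)}/H(r)$ or by $(\ell^2r)^{-1}$ thus preserves symbols. With $\psi=\mathcal D\phi$ we obtain $\psi*g=\phi+\chi$, where
\begin{equation}\label{psichi}
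\hat\psi=\ell^{d+2m-2\zeta}e^{-i\sigma r}G_1,\qquad\hat\chi=\ell^{d+2m}e^{-2i\sigma r}G_2
\end{equation}
for symbols $G_1$ and $G_2$.

\emph{Localization.} For a symbol $G$ and $\lambda\in\{\sigma,2\sigma\}$ we calculate
\begin{align*}
\partial_{\xi_j'}(e^{-i\lambda r}G)&=e^{-i\lambda r}\big(\partial_{\xi_j'}G-i\lambda\xi_j'r^{-1}G\big),\\
(\Delta_\xi+\lambda^2)(e^{-i\lambda r}G)&=e^{-i\lambda r}\big(\Delta_\xi G-2i\lambda r^{-1}\xi\cdot\nabla G-i\lambda(D-1)r^{-1}G\big).
\end{align*}
The first bracket is $\ell$ times a symbol, and the second is $\ell^2$ times a symbol. Hence the class of inverse Fourier transforms of $e^{-i\lambda r}G$ is preserved under multiplication by
\[ W_\lambda(y)=1+\ell^{-2}\norm{y'}^2+\ell^{-4}(\norm y^2-\lambda^2)^2 . \]
Plancherel's theorem and Fourier inversion, applied to \eqref{psichi}, give for every integer $N\ge0$
\begin{equation}\label{weights}
\int W_\sigma^{2N}|\psi|^2\lesssim\ell^{d+2m-4\zeta}=\ell^dt^{1-2a},\qquad\sup W_{2\sigma}^N|\chi|\lesssim1 .
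\end{equation}

\emph{Geometry.} Let $\gamma_1$ be the point of $M$ with chart coordinates $(x_1,f(x_1))$. It is within $\ell^2$ of the origin, and its tangent plane makes an angle $O(\ell)$ with the $y'$-plane.

Let $y\in M$ and $v=y-\gamma_1$. If $\norm v\notin[\sigma,1+\sigma]$, then $|\norm y^2-4\sigma^2|\gtrsim1$. Otherwise \eqref{fed} shows that the tangential part of $v$ has squared length at least $\norm v^2(1-\norm v^2/4)\gtrsim1$, so that $\norm{y'}\gtrsim1$. In both cases $W_{2\sigma}(y)\gtrsim\ell^{-2}$. By \eqref{weights}, $\chi$ is smaller on $M$ than any power of $\ell$. Since $E\psi(Y_1)=\int(\phi+\chi)\,d\mu$, summing over the packets proves \eqref{bias}.

Now let $y\in S$ with $\norm{y-\gamma_1}\le\sigma_1$. Applying \eqref{R1} at $\pi(y)$ and \eqref{R2} at $\gamma_1$, we get
\[ (1-\sigma)\norm{\pi(y)-\gamma_1}^2\le\norm{y-\gamma_1}^2-\dist(y,M)^2\lesssim\norm{y'}^2+\ell^2 . \]
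Together with $\varrho(y)\asymp\sigma^2-\dist(y,M)^2$ this implies
\begin{equation}\label{depth}
\varrho(y)+\norm{\pi(y)-\gamma_1}^2\lesssim\ell^2W_\sigma(y).
\end{equation}
If $\norm{y-\gamma_1}>\sigma_1$, then $W_\sigma(y)\gtrsim\ell^{-4}$ and \eqref{depth} holds trivially. It follows from \eqref{depth} that the sum of $W_\sigma(y)^{-d-1}$ over all packets is bounded on $S$. The Cauchy--Schwarz inequality with these weights, \eqref{depth} and \eqref{weights} bound the left side of \eqref{var} by a constant times $(h/\ell)^d\ell^dt^{1-2a}$.
\end{proof}

\begin{prop}\label{Pdec}
From the second half of the sample we can construct $\theta^*_{x_0}\in\Pi$ such that $\norm{f-\theta^*_{x_0}}_h\lesssim h^s$ with probability $1-O(n^{-s-1})$.
\end{prop}

\begin{proof}
Fix a smooth function $b\ge0$ which is supported in the unit ball of $\R^d$ and equals one near the origin. Fix a real Schwartz function $\Phi_0$ on $\R^m$ with $\Phi_0(0)=1$ whose Fourier transform vanishes on the unit ball. Let $e(x)$ be the vector of the monomials in $(x-x_0)/h$ of degree less than $s$. We define
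\begin{gather*}
k(x,z)=h^{-d}\,b\Big(\frac{x-x_0}h\Big)\frac1{|\mathcal T|}\sum_{t\in\mathcal T}\Phi_0\Big(\frac{z-q(x)}t\Big),\\
\Gamma=\int ee^\top k\,d\mu,\qquad V=\int e\,(z-q(x))^\top k\,d\mu .
\end{gather*}
Points of $M$ over $U_h$ which are not on the graph of $f$ have $\norm{z-q(x)}\gtrsim1$. Their contribution is smaller than any power of $h$. On the graph, \eqref{pil} gives $k\asymp h^{-d}b((x-x_0)/h)$. Hence the eigenvalues of $\Gamma$ are of order one. If $\Lambda$ is the coefficient matrix of $f_0-q$, then
\begin{equation}\label{normal}
V=\Gamma\Lambda+O(h^s),\qquad\norm\Lambda\lesssim h_n^s .
\end{equation}

Each entry of $\Gamma$ or $V$ has the form $\int\phi\,d\mu$. We estimate it by splitting the observations into $\lceil A\log n\rceil$ groups and taking the median of the group means of $\operatorname{Re}\mathcal D\phi(Y_j)$. By the inequalities of Chebyshev and Hoeffding, the stochastic error is
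\[ O\big((E|\mathcal D\phi(Y_1)|^2\log n/n)^{1/2}\big) \]
with probability $1-O(n^{-s-1})$, when $A$ is large. The bias is negligible by \eqref{bias}.

Lemma \ref{Ldens} and \eqref{var} give $E|\mathcal D\phi_t(Y_1)|^2\lesssim h^dt^{-a}$. Therefore
\[ \norm{\hat\Gamma-\Gamma}\lesssim\Big(\frac{\log n}{nh^dt_*^a}\Big)^{1/2}\lesssim\frac{h^s\sqrt{\log n}}{t_*}\to0 . \]

The entries of $V$ correspond to $\phi=h^{-d}|\mathcal T|^{-1}\sum_tt\phi_t$, where $\phi_t$ is built from $\Phi(w)=w_j\Phi_0(w)$. If $a>2$, then $E|\mathcal D\phi(Y_1)|^2\lesssim h^{4-2a-d}$. If $a=2$, we use $p\lesssim\lambda$ on the shell $S_\lambda=\{\lambda/2<\varrho\le\lambda\}$ and \eqref{var} with $N=2$ to obtain
\[ \Big(\int_{S_\lambda}|t\,\mathcal D\phi_t|^2p\Big)^{1/2}\lesssim h^{d/2}\min(\lambda/t,\,t/\lambda)^{1/2}. \]
We sum over $t\in\mathcal T$, square, and sum over dyadic $\lambda$. Young's inequality for sequences bounds the result by a constant times $h^d|\mathcal T|$. Thus $E|\mathcal D\phi(Y_1)|^2\lesssim h^{-d}/\log n$ for $a=2$. In both cases the definition of $h$ yields $\norm{\hat V-V}\lesssim h^s$.

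Let $\theta^*_{x_0}-q$ have the coefficient matrix $\hat\Gamma^{-1}\hat V$. By \eqref{normal} and \eqref{pil},
\[ \norm{\hat\Gamma^{-1}\hat V-\Lambda}\lesssim h^s+\norm{\hat\Gamma-\Gamma}\,h_n^s\lesssim h^s . \qedhere \]
\end{proof}

\section{Lower bounds}\label{S6}

Let $M_*$ be a fixed smooth compact manifold of reach at least two which coincides with $\R^d\times\{0\}$ in $B(0,10)$, and let $\mu_*$ be its uniform distribution. Fix a smooth function $b:\R^d\to[0,1]$ with $b(0)=1$ and support in $B(0,1/2)$. For small $h$ and a small constant $c_1$ we put
\[ \eps=c_1h^s,\qquad N=\lfloor h^{-1/8}\rfloor,\qquad J=\max(1,\lceil\beta\rceil), \]
with $J=1$ in $\mathcal B_n$. We choose sites $x_1,\dots,x_N\in B(0,1)$ at mutual distances at least $3\sqrt h$. The cylinders $C_k=B(x_k,\sqrt h)\times B(0,1)$ are then disjoint.

For $\omega\in\{0,1\}^N$ we replace the flat part of $M_*$ by the graph of
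\[ x\mapsto\eps\sum_{k=1}^N\sum_{i\in I(\omega_k)}b\Big(\frac{x-x_k}h-ie_1\Big) \]
in the first normal direction. Here $I(0)$ and $I(1)$ consist of the integers in $[0,2^J)$ with even and odd binary digit sum, respectively. This is Prouhet's classical partition. It turns the difference between the two patterns into an iterated finite difference.

Call the resulting manifold $M_\omega$, and let $\mu_\omega$ be the image of $\mu_*$ under the vertical displacement. The displacement extends to a diffeomorphism of $\R^D$ which is close to the identity in $C^2$ when $c_1$ is small. So the reach remains at least one (Federer, 1959, Theorem 4.19), $M_\omega\in\Theta$, and $\mu_\omega$ is admissible. Moreover $d_H(M_\omega,M_{\omega'})\ge\eps$ for $\omega\ne\omega'$.

Let $p_\omega$ be the density of the observations in $\mathcal A_n$. By linearity, $p_\omega=p_0+\sum_k\omega_k\delta_k$ with functions $\delta_k$ which do not depend on $\omega$.

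\begin{lem}\label{Lhell}
Uniformly in $k$ and $\omega$,
\begin{gather}
\int\big(\sqrt{p_0+\delta_k}-\sqrt{p_0}\big)^2\lesssim\mathcal H:=h^d\Big(\eps^a+\eps^2\int_\eps^{h^2}T^{a-3}\,dT+\eps^2h^{2a-4}\Big),\label{hell}\\
\int_{\R^D\setminus C_k}\delta_k^2/p_\omega\lesssim\sqrt h\,\mathcal H.\label{tail}
\end{gather}
\end{lem}

\begin{proof}
We move $x_k$ to the origin and write $y=(x,z)$ and $T=\sigma^2-\norm z^2$. It suffices to consider $\norm x\le2$ and $\norm z\le1$. Up to a constant factor, the point of $M_\omega$ over $x'$ contributes
\[ \big(T-\norm{x-x'}^2+\tau(x')\big)_+^\beta \]
to $p_\omega(y)$. Here $\tau=2z_1F-F^2$, where $F(x')$ is the height of the graph, so that $|\tau|\le3\eps$. Integration over $x'$ gives, with one and the same constant $c_2$,
\begin{equation}\label{sandwich}
c_2(T-3\eps)_+^{a-1}\le p_\omega(y)\le c_2(T+3\eps)_+^{a-1}.
\end{equation}
The bumps of site $k$ lie in the ball $B_0=B(0,2^Jh)$. Hence $\delta_k(y)=0$ unless $T\ge-3\eps$ and $\norm x\le\sqrt{T+3\eps}+2^Jh$. We distinguish three ranges of $T$, using large constants $C_1\gg C_2^2$.

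For $T\le6\eps$ the support of $\delta_k$ has volume $O(h^d\eps)$, and the densities are $O(\eps^{a-1})$. This gives the first term of $\mathcal H$.

For $T>6\eps$ we have $p_\omega\asymp T^{a-1}$, and we bound the integrand in \eqref{hell} by $\delta_k^2/p_0$. If $T\le C_1h^2$, then $|\delta_k|\lesssim\eps T^{a-2}$ by \eqref{sandwich}, and $\norm x\lesssim h$ on the support. This range contributes $O(\mathcal H)$.

For $T>C_1h^2$ we claim that
\begin{equation}\label{far}
|\delta_k(y)|\lesssim\eps h^d(h\sqrt T)^{\beta-1}\big(1+|\sqrt T-\norm x|/h\big)^{-1}.
\end{equation}
Suppose first that $|\sqrt T-\norm x|\le C_2h$, and put $u(x')=T-\norm{x-x'}^2$. Then
\[ |\delta_k(y)|\lesssim\int_{B_0}\big[(u+3\eps)_+^\beta-(u-3\eps)_+^\beta\big]\,dx' . \]
On $B_0$ we have $|u|\lesssim h\sqrt T$ and $\norm{\nabla u}\asymp\sqrt T$. By the coarea formula, the image of Lebesgue measure on $B_0$ under $u$ has density $O(h^{d-1}/\sqrt T)$. The integral is therefore $O(h^{d-1}T^{-1/2}\eps(h\sqrt T)^\beta)$, as claimed.

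If $\norm x>\sqrt T+C_2h$, then $\delta_k(y)=0$. It remains to treat $\norm x<\sqrt T-C_2h$, where $U=T-\norm x^2\asymp\sqrt T(\sqrt T-\norm x)$. The effect of a single bump at the origin is a multiple of
\[ \int_0^1\!\!\int\beta\,\tau(x')\big(T-\norm{x-x'}^2+\lambda\tau(x')\big)^{\beta-1}dx'\,d\lambda , \]
with $\tau$ now belonging to this bump alone. Its derivatives of order $J$ in $x$ are $O(\eps h^dU^{\beta-1}(\sqrt T/U)^J)$. By the choice of $I(0)$ and $I(1)$, the function $\delta_k$ arises from it, up to sign, by taking finite differences in $x$ with the steps $he_1,2he_1,\dots,2^{J-1}he_1$. Hence
\[ |\delta_k(y)|\lesssim\eps h^dU^{\beta-1}(h\sqrt T/U)^J , \]
and \eqref{far} follows from $J\ge\beta$.

Squaring \eqref{far} and integrating over $\norm x\le\sqrt T+C_2h$, we obtain
\[ \int\frac{\delta_k^2}{p_\omega}\,dx\lesssim\frac{\eps^2h^{2d}(h\sqrt T)^{2\beta-2}\,hT^{(d-1)/2}}{T^{\beta+d/2}}=h^d\eps^2h^{2a-3}\,T^{-3/2}. \]
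Integration over $\{z:T>C_1h^2\}$ gives the last term of $\mathcal H$. Outside $C_k$ the function $\delta_k$ vanishes unless $T\ge h/2$. Integration over this set gives \eqref{tail}.
\end{proof}

\begin{prop}\label{Plow}
The minimax risk is $\gtrsim r_n$ in $\mathcal A_n$. In $\mathcal B_n$ with $a=1$ and uniform laws on the tube, it is bounded below by a constant times \eqref{rateB}.
\end{prop}

\begin{proof}
We pass to Poisson point processes. The Hellinger affinity of two such processes with intensities $\lambda_1,\lambda_2$ equals
\begin{equation}\label{ppp}
\exp\Big(-\frac12\int\big(\sqrt{\lambda_1}-\sqrt{\lambda_2}\big)^2\Big),
\end{equation}
see Section 6 of Meister and Rei{\ss} (2013).

In $\mathcal A_n$ take $h=c_3r_n^{1/s}$. The quantity $\mathcal H$ is of order $h^{as+d}$, $h^{2s+d}\log(1/h)$ and $h^{2s+2a+d-4}$ in the three cases of Theorem \ref{T1}, respectively. Thus $n\mathcal H/\log n$ is as small as we wish when $c_3$ is small, while $\log N\asymp\log n$. A process with intensity $2np_\omega$ provides $n$ i.i.d.\ observations with probability tending to one. Put $\tilde p_\omega=p_0+\sum_k\omega_k\delta_k1_{C_k}\ge0$. By \eqref{tail},
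\[ n\int\big(\sqrt{p_\omega}-\sqrt{\tilde p_\omega}\big)^2\le n\int\frac{(p_\omega-\tilde p_\omega)^2}{p_\omega}\lesssim nN^2\sqrt h\,\mathcal H\to0 . \]
By \eqref{ppp} we may therefore use the intensity $2n\tilde p_\omega$ instead.

Give $\omega$ the uniform prior. The restrictions of the process to the cylinders $C_k$ are independent, the $k$-th one depends only on $\omega_k$, and the rest of the process is uninformative. The Bayes error for $\omega_k$ is at least a quarter of the squared affinity. By \eqref{ppp} and \eqref{hell} it is at least $N^{-1/2}$ when $c_3$ is small. So every procedure recovers $\omega$ with probability at most $(1-N^{-1/2})^N\to0$. An estimator with $d_H(\hat M,M_\omega)<\eps/2$ determines $\omega$, and hence the risk is $\gtrsim\eps\asymp r_n$.

In $\mathcal B_n$ take $h=c_3h_n$. Let $S_\omega$ and $S_*$ be the tubes of $M_\omega$ and $M_*$, and use the intensity $2n|S_*|^{-1}1_{S_\omega}$, where $|S_*|\asymp\sigma^m$ is the volume. Off the bumps the normal spaces of $M_\omega$ are vertical. Since normal segments of length less than one do not intersect, changing $\omega_k$ alters the tube only over $B(x_k,2^Jh)$, and there the tube depends on $\omega_k$ alone. The altered set has volume $O(h^d\sigma^{m-1}\min(\eps,\sigma))$. In particular $|S_\omega|/|S_*|\to1$, so the process again provides $n$ uniform observations with probability tending to one. The integral in \eqref{ppp} for a change of $\omega_k$ is
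\[ \lesssim nh^d\min(1,\eps/\sigma)\le c_3^dA\log n . \]
The previous argument applies and gives the lower bound $\eps\asymp h_n^s$, up to a constant.
\end{proof}

\section{Final proof}\label{S7}

The lower bounds in both theorems are contained in Proposition \ref{Plow}.

For Theorem \ref{T2}(a) put $h=h_n$, and let $x_0$ run through the grid $(h/\sqrt d)\Z^d\cap B(0,\rho)$ in every chart. There are $O(h^{-d})=O(n)$ such points. Let $\hat M$ be the union of the patches
\[ \{(x,\hat\theta_{x_0}(x)):\ x\in U_h\}. \]
The windows cover $B(0,\rho/2)$ in each chart. So Corollary \ref{Cext} gives $d_H(\hat M,M)\le Kh^s$ with probability $1-O(n^{-s})$. If the construction is not well defined, or $\hat M\not\subset B(0,C_\Theta+1)$, we return the origin. The loss is then bounded, and the exceptional event contributes $O(n^{-s})=O(h^s)$ to the risk.

To count operations, note that the charts and the initial polynomials involve only the bounded set $\tilde M$. For each $x_0$ the remaining steps use $O(n)$ observations in total. The coordinates \eqref{coord} of an observation are found by minimizing a uniformly convex function of $d$ variables. Each $R_q$ is a convex function of a bounded number of variables and may be minimized over a bounded set of coefficients. An additional error $O(h^s)$ in these computations does not affect \eqref{up} and \eqref{low}. The ellipsoid method reaches this accuracy with $O(\log n)$ evaluations. This leads to $O(n\log^Cn)$ operations for each $x_0$ and proves Theorem \ref{T2}.

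By Lemma \ref{Ldens}, the same estimator gives the upper bound in the first case of Theorem \ref{T1}. In the other two cases we put $h=r_n^{1/s}$, apply Corollary \ref{Cext} on the corresponding grid, and form $\hat M$ from the polynomials $\theta^*_{x_0}$ of Proposition \ref{Pdec}. A union bound over the $O(n)$ grid points shows that $d_H(\hat M,M)\lesssim r_n$ with probability $1-O(n^{-s})$. This proves Theorem \ref{T1}.\hfill$\square$

\section{Discussion}\label{S8}

\subsection{General remarks}
The phase transition can be read off from \eqref{hell}. A bump of height $\eps$ and width $h$ is seen by the observations at depth $T\in[\eps,h^2]$ with total weight $h^d\eps^2\int T^{a-3}dT$. For $a<2$ the integral is dominated by its lower end, and the local extremes suffice. This is the situation of Meister and Rei{\ss} (2013), whose Poisson model has $a=1$. For $a>2$ the upper end dominates. Beyond depth $h^2$ the noise averages over regions wider than the bump, which explains why the rate remains slower than in regular regression. For $a=2$ all dyadic depths contribute equally, and their number cancels the logarithm caused by the supremum loss. For $s=2$ the range of depths collapses, so the extremes are rate optimal for every $a$.

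By the Markov inequality, the derivatives of our polynomials estimate the tangent spaces with error $O(h^{s-1})$, where $h$ is the final bandwidth. For $s>2$ they estimate the second fundamental form with error $O(h^{s-2})$.

\subsection{Exactly uniform fibres}
In the model of Genovese et al.\ (2012a) the density at $\gamma+\nu$ is proportional to $1/\det(I-L_\nu)$, where $L_\nu$ is the shape operator of $M$ at $\gamma$. This factor is bounded away from zero, so Theorem \ref{T2}(a) applies. The laws in our lower bound are uniform on the tube. They are perpendicular noise models whose fibre densities are bounded above and below, but vary with the curvature. If the fibre law is known to be exactly uniform, the determinant carries additional information on the curvature, and our lower bound does not cover this submodel. There we claim only that the requested rate is attained by a tractable estimator.

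\subsection{Limitations}
The ambient dimension affects neither the rates nor the exponent of $n$ in the running time of Theorem \ref{T2}. It does affect the constants, and the lattice in Lemma \ref{Lpilot} and the candidate set for $s=2$ grow exponentially with $D$. The correction in Section \ref{S5} requires the error density to be known, and the running time of Theorem \ref{T2} is not claimed for it. The bandwidths depend on $s$ and $a$, and we have not studied adaptation to these parameters.

\section*{References}
\begin{small}
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Aamari, E. and Levrard, C. (2019). Nonasymptotic rates for manifold, tangent space and curvature estimation. {\it Ann. Statist.} {\bf 47}, 177--204.

Aizenbud, Y. and Sober, B. (2021). Non-parametric estimation of manifolds from noisy data. arXiv:2105.04754.

Belomestny, D. and Goldenshluger, A. (2021). Density deconvolution under general assumptions on the distribution of measurement errors. {\it Ann. Statist.} {\bf 49}, 615--649.

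Cand\`es, E.J. and Demanet, L. (2005). The curvelet representation of wave propagators is optimally sparse. {\it Comm. Pure Appl. Math.} {\bf 58}, 1472--1528.

Cand\`es, E.J. and Donoho, D.L. (2002). Recovering edges in ill-posed inverse problems: optimality of curvelet frames. {\it Ann. Statist.} {\bf 30}, 784--842.

Federer, H. (1959). Curvature measures. {\it Trans. Amer. Math. Soc.} {\bf 93}, 418--491.

Genovese, C.R., Perone-Pacifico, M., Verdinelli, I. and Wasserman, L. (2012a). Minimax manifold estimation. {\it J. Mach. Learn. Res.} {\bf 13}, 1263--1291.

Genovese, C.R., Perone-Pacifico, M., Verdinelli, I. and Wasserman, L. (2012b). Manifold estimation and singular deconvolution under Hausdorff loss. {\it Ann. Statist.} {\bf 40}, 941--963.

Genovese, C.R., Perone-Pacifico, M., Verdinelli, I. and Wasserman, L. (2012c). The geometry of nonparametric filament estimation. {\it J. Amer. Statist. Assoc.} {\bf 107}, 788--799.

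Groeneboom, P. and Jongbloed, G. (2003). Density estimation in the uniform deconvolution model. {\it Statist. Neerlandica} {\bf 57}, 136--157.

Hall, P. and van Keilegom, I. (2009). Nonparametric ``regression'' when errors are positioned at end-points. {\it Bernoulli} {\bf 15}, 614--633.

Jirak, M., Meister, A. and Rei{\ss}, M. (2014). Adaptive function estimation in nonparametric regression with one-sided errors. {\it Ann. Statist.} {\bf 42}, 1970--2002.

Kim, A.K.H. and Zhou, H.H. (2015). Tight minimax rates for manifold estimation under Hausdorff loss. {\it Electron. J. Stat.} {\bf 9}, 1562--1582.

Meister, A. and Rei{\ss}, M. (2013). Asymptotic equivalence for nonparametric regression with non-regular errors. {\it Probab. Theory Related Fields} {\bf 155}, 201--229. Section numbers refer to arXiv:1101.5248.

Niyogi, P., Smale, S. and Weinberger, S. (2008). Finding the homology of submanifolds with high confidence from random samples. {\it Discrete Comput. Geom.} {\bf 39}, 419--441.

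Olver, F.W.J. (1974). {\it Asymptotics and Special Functions}, Academic Press, New York.

Puchkin, N. and Spokoiny, V. (2022). Structure-adaptive manifold estimation. {\it J. Mach. Learn. Res.} {\bf 23}(40), 1--62.

Smith, H.F. (1998). A parametrix construction for wave equations with $C^{1,1}$ coefficients. {\it Ann. Inst. Fourier} {\bf 48}, 797--835.

Stein, E.M. and Weiss, G. (1971). {\it Introduction to Fourier Analysis on Euclidean Spaces}, Princeton University Press.
\end{small}

\end{document}
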